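# Discontinuous Galerkin Methods for Maxwell's Equations in Nonlinear Optical Media: Convergence Past Shock Formation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a medium with an instantaneous Kerr response, light can steepen into shocks, and the error estimates for high order methods end when this happens. We study the one-dimensional Maxwell system with Lorentz dispersion and with both Kerr and Raman nonlinearities. It is discretized by a space-time discontinuous Galerkin method of arbitrary degree $k\ge1$, with any consistent numerical flux, a linear spectral viscosity, and no limiter. For data of bounded variation and a sufficiently weak nonlinearity, we prove that the numerical solutions converge in $L^1$, at an algebraic rate, to the vanishing viscosity solution, whatever shocks it contains. The same scheme has order greater than $k+\frac12$ when the solution is smooth. Both results hold, for small data, for every strictly hyperbolic system coupled to ordinary differential equations. Neither genuine nonlinearity nor an entropy is required.

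## 1. Introduction

An intense light pulse changes the refractive index of the medium that carries it. Time domain simulations of this effect solve Maxwell's equations together with ordinary differential equations (ODEs) for the polarization. A standard model combines linear Lorentz dispersion, an instantaneous Kerr response and a delayed Raman response. For this model in one dimension, Bokil, Cheng, Jiang and Li [5] designed energy stable discontinuous Galerkin (DG) methods of arbitrary order in space. They proved error estimates for smooth solutions when the nonlinearity is weak. The methods were extended to several dimensions in [18].

The Kerr term makes the system quasilinear, and a carrier wave can break into shocks [12]. We ask what can be proved from then on. Energy stability does not settle the question. An energy conserving scheme cannot converge in the energy norm to a solution that loses energy at a shock. For a dissipative scheme, an energy bound gives neither compactness nor uniqueness of the limit.

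For scalar laws, convergence past shocks is known for DG methods with shock capturing [15], for damped DG methods with convex fluxes [22], and for the spectral viscosity method [19, 20]. For certain $2\times2$ systems, compensated compactness gives subsequential convergence of first order schemes [11]. For larger systems, entropy stable space-time DG solutions that remain bounded converge to measure-valued solutions [14]. For general systems with small total variation, convergence is known for the Glimm scheme [13], front tracking, vanishing viscosity [4] and the semi-discrete upwind scheme [3]. The fully discrete case is discussed as a major open problem in [6, 7]. The total variation of Godunov approximations can grow without bound [2], and the estimates of [7] are a posteriori. We know of no published a priori convergence theorem for a high order method applied to general systems with shocks.

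The optical model also lies outside the cited theory of vanishing viscosity. It has a source term and an eigenvalue of multiplicity four, so neither [4] nor its extension to balance laws [9] applies. Genuine nonlinearity fails wherever the electric field vanishes, so the convergence rate of [8] is not available.

In this work, we use a DG method of degree $k$ in space and time, with time step proportional to the mesh size $h$. We add a viscosity $\nu=h^\beta$ that acts only on high wave numbers and does not depend on the solution. For $0<\beta<2k/(2k+3)$ and small data of bounded variation, we prove on a given time interval that

$$\|U_h-U\|_{L^1}\le Ch^{\beta/4}\quad\text{with or without shocks},\qquad \|U_h-U\|_{L^2}\le Ch^{k+1-\beta/2}\quad\text{if }U\text{ is smooth}.$$

These are Theorems 6.1 and 6.2. No bound on the numerical solution is assumed. The central, alternating and upwind fluxes of [5] are all allowed, and so is any ratio of Raman to Kerr response. The theorems cover general strictly hyperbolic systems coupled to ODEs, for example the full Euler equations near a constant state.

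The main tool is an $L^1$ estimate for the linearized viscous system, uniform in $\nu$. For strictly hyperbolic systems without sources such an estimate is due to Bianchini and Bressan [4], who use a center manifold of traveling waves. We need a version that tolerates sources, and we give a self-contained proof. It diagonalizes the operator $f'(u)-\partial_x$ exactly, by the Riccati reduction of dichotomy theory [10]. All interaction terms then become products or Wronskians of scalar solutions. We bound them by versions of Glimm's potential [13] and of the area and length functionals of [4], written for two particles in the manner of [17]. Treating spectral viscosity as a bounded perturbation of ordinary viscosity follows [19]. The duality argument for the scheme is in the tradition of [16, 21].

Section 2 introduces the model, and Section 3 the scheme. Sections 4 and 5 establish stability and convergence for the viscous problem. Section 6 contains the error estimates, and Section 7 gives conclusions and limitations.

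## 2. Physical Model: Maxwell's Equations as a PDE-ODE System

On $\Omega=\mathbb R/\mathbb Z$, the dimensionless model of [5] is

$$\begin{aligned}
&H_t=E_x,\qquad D_t=H_x,\\
&P_t=J,\qquad J_t=-J/\tau-\omega_0^2P+\omega_p^2E,\\
&Q_t=\sigma,\qquad \sigma_t=-\sigma/\tau_v-\omega_v^2Q+\omega_v^2E^2,\\
&D=\epsilon_\infty E+a(1-\theta)E^3+P+a\theta QE .
\end{aligned}\tag{2.1}$$

Here $a,\epsilon_\infty,\omega_0,\omega_p,\omega_v>0$, $\theta\in[0,1]$, and $\tau,\tau_v\in(0,\infty]$. Multiplying $H,D,E,P,J$ by $\sqrt a$ and $Q,\sigma$ by $a$ reduces the system to $a=1$.

Near the origin, the last equation determines $E$ as a smooth function of $(D-P,Q)$. With $u=(H,D-P,Q)$ and $p=(P,J,\sigma)$, the model takes the form

$$U_t+F(U)_x=G(U),\qquad U=(u,p)\in\mathbb R^n\times\mathbb R^m,\qquad F(U)=(f(u),0),\tag{2.2}$$

with $f=(-E,-H,0)$. The eigenvalues of $f'(0)$ are $0$ and $\pm\epsilon_\infty^{-1/2}$.

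From now on, (2.2) is any system, with $m\ge0$, that satisfies the following.

**Assumption.** The functions $f$ and $G$ are smooth, $G(0)=0$, and $f'(0)$ has $n$ distinct real eigenvalues $\lambda_i^0$.

Only values near the origin will matter. We therefore extend $f$ and $G$ so that their derivatives of every positive order are bounded. After a linear change of variables, $f'(0)$ is diagonal.

We fix $T>0$ and take data with

$$\|U_0\|_{BV}:=\|U_0\|_{L^1}+\operatorname{TV}(U_0)\le\delta,\tag{2.3}$$

where $\delta>0$ depends on the system and on $T$. By the scaling above, any data of bounded variation for (2.1) satisfy (2.3) once $a$ is small enough.

Fix an even function $\chi\in C_c^\infty(\mathbb R)$ equal to one near zero, and let $\chi_r$ be the Fourier multiplier with symbol $\chi(r\xi)$. For small $\nu>0$ and $\kappa\in[0,1]$, let $U^{\nu,\kappa}$ solve

$$U_t+F(U)_x=\nu U_{xx}+G(U)+\kappa\mathcal KU,\qquad U(0)=\chi_\nu U_0,\qquad \mathcal K=-\nu\chi_{\sqrt\nu}\,\partial_x^2 .\tag{2.4}$$

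The nonlinearities are globally Lipschitz. The solution is therefore global and smooth, and it depends smoothly on the data and parameters.

For $\kappa=0$, (2.4) is the usual viscous approximation. For $\kappa=1$, the viscous term is the spectral viscosity $\nu(1-\chi_{\sqrt\nu})U_{xx}$. The operator $\mathcal K$ is convolution with an even Schwartz kernel of mean zero and width $\sqrt\nu$. Hence

$$\|\mathcal KV\|_{L^q}\le C\|V\|_{L^q}\quad(1\le q\le\infty),\qquad \|\mathcal KV\|_{L^1}\le C\sqrt\nu\,\operatorname{TV}(V).\tag{2.5}$$

As in [4], the solution of (2.2) that we seek is the limit of $U^{\nu,0}$ as $\nu\to0$. Theorem 5.3 shows that this limit exists.

Throughout, $C$ and $c$ denote positive constants independent of $h$, $\nu$ and $\kappa$.

## 3. Fully Discrete Scheme: Discontinuous Galerkin Method

Take a quasi-uniform mesh of $\Omega$ with elements $I_j$ and size $h$. Let $V_h$ be the space of vector valued piecewise polynomials of degree at most $k\ge1$. At an interface, write $[\varphi]=\varphi^+-\varphi^-$ and $\{\varphi\}=\frac12(\varphi^++\varphi^-)$.

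Divide $[0,T]$ into slabs $T_n=(t^n,t^{n+1}]$ of length $\Delta t$, with $\Delta t/h$ bounded above and below. Let $W_h$ consist of the functions that are polynomials of degree at most $k$ in $t$ on each slab, with values in $V_h$. We write $\varphi^n=\varphi(t^n)$, and $\varphi^{n,+}$ for the limit from the right. The $L^2$ inner product, norm and projection onto $V_h$ are $(\cdot,\cdot)$, $\|\cdot\|_2$ and $\pi_h$.

Let $\widehat F$ be any Lipschitz flux with $\widehat F(V,V)=F(V)$. For (2.1), one may take $\widehat F=(-\widehat E,-\widetilde H,0,0,0,0)$ with any of the flux pairs of [5], evaluating $E$ pointwise from the constitutive law. Define

$$c_h(V,\varphi)=-\sum_j\int_{I_j}F(V)\cdot\varphi_x\,dx-\sum_j\big(\widehat F(V^-,V^+)\cdot[\varphi]\big)_{j+1/2},$$

$$a_h(V,\varphi)=\sum_j\int_{I_j}V_x\cdot\varphi_x\,dx+\sum_j\Big(\{V_x\}\cdot[\varphi]+\{\varphi_x\}\cdot[V]+\frac{C_p}h[V]\cdot[\varphi]\Big)_{j+1/2},$$

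where the penalty constant $C_p$ is fixed and sufficiently large.

The scheme starts from $U_h^0=\pi_h\chi_\nu U_0$. It seeks $U_h\in W_h$ such that, for every $n$ and every $\varphi\in W_h$,

$$\int_{T_n}\Big[(\partial_tU_h,\varphi)+c_h(U_h,\varphi)+\nu a_h(U_h,\varphi)-\big(G(U_h)+\mathcal KU_h,\varphi\big)\Big]dt+(U_h^{n,+}-U_h^n,\varphi^{n,+})=0.\tag{3.1}$$

We use the notation

$$|\varphi|_h^2=\sum_j\int_{I_j}|\varphi_x|^2dx+\sum_j\big(h^{-1}|[\varphi]|^2+h|\{\varphi_x\}|^2\big)_{j+1/2},\qquad \|\varphi\|_h^2=|\varphi|_h^2+\|\varphi\|_2^2,$$

$$\langle\varphi\rangle^2=\|\varphi\|_2^2+h\sum_j\big(|\varphi^-|^2+|\varphi^+|^2\big)_{j+1/2}.$$

On $V_h$ we have $\langle\varphi\rangle\le C\|\varphi\|_2$ and $a_h(\varphi,\varphi)\ge c|\varphi|_h^2$; see [1]. For piecewise smooth functions,

$$|a_h(V,\varphi)|\le C|V|_h|\varphi|_h,\qquad |c_h(V,\varphi)-c_h(V',\varphi)|\le C\langle V-V'\rangle|\varphi|_h.\tag{3.2}$$

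The form $a_h$ is symmetric, and $a_h(V,\varphi)=-(V,\varphi_{xx})$ when $\varphi$ is smooth.

Unless stated otherwise, we now work in the **stretched variables** $(x/\nu,t/\nu)$. With $\ell=1/\nu$, the domain becomes $\Omega_\ell=\mathbb R/\ell\mathbb Z$ and the final time becomes $T\ell$. Equation (2.4) reads

$$U_t+F(U)_x=U_{xx}+\nu\mathcal G(U),\qquad \mathcal G(U)=G(U)+\kappa\mathcal KU.\tag{3.3}$$

The scheme and the norms transform in the same way, with mesh size $\varepsilon=h/\nu$ and time step comparable to $\varepsilon$. We always have $\varepsilon\to0$.

**Lemma 3.1 (One time step).** *Suppose that $\zeta\in W_h$ satisfies*

$$\int_{T_n}\big[(\zeta_t,\varphi)+a_h(\zeta,\varphi)\big]dt+(\zeta^{n,+}-\zeta^n,\varphi^{n,+})=\int_{T_n}r(\varphi)\,dt\qquad\forall\varphi\in W_h,\tag{3.4}$$

*where $|r(\varphi)|\le(C\|\zeta\|_2+\varrho)\|\varphi\|_h$ for a constant $\varrho$. Then, for small $\varepsilon$,*

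$$\|\zeta^{n+1}\|_2^2-\|\zeta^n\|_2^2+c\int_{T_n}|\zeta|_h^2\,dt\le C\int_{T_n}(\|\zeta\|_2^2+\varrho^2)\,dt,\tag{3.5}$$

$$\sup_{T_n}\|\zeta-\zeta^{n+1}\|_2^2\le C\int_{T_n}(\|\zeta\|_h^2+\varrho^2)\,dt,\tag{3.6}$$

$$\sup_{T_n}\|\zeta\|_2^2\le C(\|\zeta^n\|_2^2+\varepsilon\varrho^2).\tag{3.7}$$

*Proof.* Taking $\varphi=\zeta$ gives (3.5).

Next take $\varphi=(t-t^n)\zeta_t$. The jump term vanishes, and $\int_{T_n}\|\varphi\|_h^2\le C\int_{T_n}\|\zeta\|_h^2$ by an inverse inequality in time. Thus $\int_{T_n}(t-t^n)\|\zeta_t\|_2^2$ is bounded by the right side of (3.6). It controls the left side by equivalence of norms on polynomials.

Combining (3.5) and (3.6), and absorbing $C\varepsilon\sup_{T_n}\|\zeta\|_2^2$, gives (3.7). ∎

The lemma shows that (3.1) is uniquely solvable for small $\varepsilon$. Freeze the convection and source terms at some $V\in W_h$. By (3.7), the resulting linear problem on $T_n$ has a unique solution. By (3.2) and (3.7), the map from $V$ to that solution has Lipschitz constant $C\sqrt\varepsilon$ in $L^\infty(T_n;L^2)$, so it is a contraction.

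## 4. Viscous Problem: Stability Analysis

Let $U$ solve (3.3) on $[0,t_*]$, with $t_*\le T\ell$. We write $\|\cdot\|_1$ for the $L^1$ norm on $\Omega_\ell$ or $\Omega_\ell^2$, and $\|X\|_*=\int_0^{t_*}\|X\|_1\,dt$. Assume for the moment that

$$\|U_x\|_1+\|U_t\|_1+\nu\|U\|_1\le\delta_1\quad\text{on }[0,t_*].\tag{4.1}$$

The small number $\delta_1$ is fixed below, and the constants $C$ do not depend on it. From (4.1) and (3.3) we get $\|U\|_\infty\le\delta_1$ and $\|U_x\|_\infty\le\|U_{xx}\|_1\le C\delta_1$.

Let $g_0$ be the smallest gap between the $\lambda_i^0$, with $g_0=1$ if $n=1$. Put

$$c_0=g_0/16,\qquad \omega(x,y)=e^{-c_0d(x,y)},$$

where $d$ is the distance on $\Omega_\ell$.

**Lemma 4.1 (Nonlocal diagonalization).** *There are smooth matrices $R=(r_1,\dots,r_n)=I+O(\delta_1)$ and $\Lambda=\operatorname{diag}(\lambda_i)=f'(0)+O(\delta_1)$, with $R_x$ and $\Lambda_x$ bounded, such that*

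$$R_x=f'(u)R-R\Lambda.\tag{4.2}$$

*There are also kernels $K_i$, with $|K_i|\le C\omega$, such that*

$$\partial_xr_i(x)=\int K_i(x,y)u_x(y)\,dy,\qquad \partial_tr_i(x)=\int K_i(x,y)u_t(y)\,dy.\tag{4.3}$$

*Proof.* Seek $r_i=e_i+\rho$ with $\rho_i=0$, and set $\lambda_i=(f'(u)r_i)_i$. With $B=f'(u)-f'(0)$, the $i$th column of (4.2) becomes

$$\partial_x\rho_j-(\lambda_j^0-\lambda_i^0)\rho_j=(Br_i)_j-(Br_i)_i\,\rho_j,\qquad j\ne i.$$

The operator on the left is invertible on bounded functions on $\mathbb R$, with a kernel bounded by $e^{-g_0|x-y|}$. Since $B=O(\delta_1)$, the contraction principle gives a unique small solution. It is periodic and smooth.

Apply $\partial=\partial_x$ or $\partial=\partial_t$ to this equation. In both cases the right side becomes $M_1\partial\rho+M_2\partial u$, with the same matrices $M_1=O(\delta_1)$ and $M_2=O(1)$. The Neumann series for $\partial\rho$ converges in the class of kernels bounded by $Ce^{-c_0|x-y|}$. Summing over periods gives $K_i$. ∎

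It is essential that the same kernel appears in both formulas of (4.3).

Define the scalar operators $\mathcal D_i=\lambda_i-\partial_x$ and $\mathcal L_i=\partial_t+\partial_x\mathcal D_i$. Without an index, $\mathcal D$ and $\mathcal L$ act componentwise. On $\Omega_\ell^2$, for a pair of indices $i,j$, let

$$\mathcal D_x=\lambda_i(x)-\partial_x,\qquad \mathcal D_y=\lambda_j(y)-\partial_y,\qquad \mathcal L_{ij}=\partial_t+\partial_x\mathcal D_x+\partial_y\mathcal D_y .$$

For scalar functions, write $(q\otimes v)(x,y)=q(x)v(y)$ and $q\wedge v=q\otimes v-v\otimes q$. Then

$$\mathcal L_{ij}(q\otimes v)=\mathcal L_iq\otimes v+q\otimes\mathcal L_jv.$$

**Lemma 4.2 (Interaction estimates).** *Let $\mathcal L$ be $\mathcal L_i$ or $\mathcal L_{ij}$. Let $X$ be smooth and vector valued, with*

$$\mathcal LX=\operatorname{div}\Theta+\Xi,\qquad |\Theta|\le\gamma|X|,\qquad 0\le\gamma\le c_0/4 .$$

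*Put $\mathcal N=\|X(0)\|_1+\|\Xi\|_*+\gamma\|\Theta\|_*$.*

*(a) We have $\sup_t\|X\|_1\le\mathcal N$. If $X$ has no zeros and $\hat X=X/|X|$, then $\big\||X||\nabla\hat X|^2\big\|_*\le2\mathcal N$.*

*(b) Let $\mathcal L=\mathcal L_{ij}$. If $i\ne j$, or if $X$ vanishes on $x=y$, then $\|\omega X\|_*\le C\mathcal N$.*

*(c) Every smooth $Y$ on $\Omega_\ell^2$ satisfies $\|\omega\nabla Y\|_*\le C\big(\|Y(0)\|_1+\|\omega Y\|_*+\|\omega\mathcal L_{ij}Y\|_*\big)$.*

*Proof.* Let $\varpi>0$ solve $\mathcal L\varpi=0$ with $\varpi(0)=1$. We may append $\epsilon\varpi$ to $X$ as an extra component and let $\epsilon\to0$ at the end. So assume that $X$ has no zeros. We have

$$\hat X\cdot\mathcal LX=\mathcal L|X|+|X||\nabla\hat X|^2,\qquad \hat X\cdot\operatorname{div}\Theta=\operatorname{div}(\hat X\cdot\Theta)-\nabla\hat X:\Theta .$$

Young's inequality then gives

$$\mathcal L|X|+\tfrac12|X||\nabla\hat X|^2\le\operatorname{div}(\hat X\cdot\Theta)+|\Xi|+\tfrac12\gamma|\Theta| .\tag{4.4}$$

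Integration proves (a).

For (b), test (4.4) with a periodic weight $\psi(y-x)$ such that $0\le\psi\le C$:

$$\frac d{dt}\iint\psi|X|\le\iint\Big(2\psi''+\big(\lambda_j(y)-\lambda_i(x)\big)\psi'+2\gamma|\psi'|\Big)|X|+C\big(\|\Xi\|_1+\gamma\|\Theta\|_1\big).$$

If $i\neq j$, we may assume by symmetry that $\lambda_j(y)-\lambda_i(x)\ge8c_0$. Take $\psi'=\bar\omega-\omega$, where $\bar\omega=O(\nu)$ is the mean of $\omega$. Then $|\psi''|\le c_0\omega$, and the bracket is at most $-c_0\omega+C\nu$. The term $C\nu\|X\|_*$ is at most $CT\mathcal N$ by (a).

If $i=j$, take $\psi=1-\omega$. Then $|\psi'|=c_0\omega$, and $\psi''\le-c_0^2\omega$ apart from a Dirac mass on $x=y$. That mass contributes nothing in the limit $\epsilon\to0$, because $X$ vanishes there. Since $|\lambda_i(y)-\lambda_i(x)|\le C\delta_1$, the remaining bracket is at most $-c_0^2\omega$. In both cases, integration in time proves (b).

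For (c), let $\lambda=(\lambda_i(x),\lambda_j(y))$ and write

$$(\partial_t-\Delta+\mu)Y=\mathcal L_{ij}Y+(\mu-\operatorname{div}\lambda)Y-\lambda\cdot\nabla Y .$$

Since $\log\omega$ is Lipschitz, $\|\omega\nabla e^{t\Delta}V\|_1\le Ct^{-1/2}e^{Ct}\|\omega V\|_1$. In Duhamel's formula, the last term therefore contributes at most $C(\mu-C)^{-1/2}\|\omega\nabla Y\|_*$. It is absorbed when $\mu$ is a large constant. ∎

We apply these lemmas to the linear equation

$$z_t+(f'(u)z)_x-z_{xx}=\gamma u_{xx}+\Sigma .\tag{4.5}$$

In this section $\gamma=0$. The general case is needed in Section 5.

Define the components $q,v,w$ by

$$z=Rq,\qquad u_x=Rv,\qquad u_t=-Rw.$$

By (4.2), $f'(u)z-z_x=R\,\mathcal Dq$. Applying this to $u_x$ and using (3.3), we find

$$\mathcal Dv=w+b,\qquad \|b\|_\infty\le C\nu\delta_1,\tag{4.6}$$

where $Rb$ is the $u$-component of $\nu\mathcal G(U)$.

With $g=\mathcal Dq-\gamma v$, equation (4.5) is $(Rq)_t+(Rg)_x=\Sigma$. Hence

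$$\mathcal Lq=\gamma v_x+\phi_q,\qquad R\phi_q=\Sigma-\sum_i\big(q_i\,\partial_tr_i+g_i\,\partial_xr_i\big).$$

By (4.3), the $i$th term of the sum equals $\sum_j\int K_i(x,y)r_j(y)W_{ij}(x,y)\,dy$, where

$$W_{ij}=g_i\otimes v_j-q_i\otimes w_j.$$

Therefore

$$\|\phi_q\|_*\le C\|\Sigma\|_*+C\sum_{i,j}\|\omega W_{ij}\|_* .\tag{4.7}$$

Using (4.6) when $i=j$, we can write

$$W_{ij}=\mathcal D_x(q_i\otimes v_j)-q_i\otimes w_j-\gamma v_i\otimes v_j\qquad(i\ne j),\tag{4.8}$$

$$W_{ii}=\mathcal D_x(q_i\wedge v_i)-q_i\wedge w_i+b_i\otimes q_i-\gamma v_i\otimes v_i .\tag{4.9}$$

Both $u_x$ and $-u_t$ solve (4.5) with $\gamma=0$. Their sources satisfy $\|\Sigma\|_*\le C\delta_1$, by (4.1) and (2.5). Thus $\phi_v=\mathcal Lv$ and $\phi_w=\mathcal Lw$ also obey (4.7).

**Proposition 4.3.** *If $\delta_1$ is small enough, then*

$$\sup_t\big(\|v\|_1+\|w\|_1\big)+\|\phi_v\|_*+\|\phi_w\|_*\le C\delta_1,\tag{4.10}$$

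*and every solution of (4.5) with $\gamma=0$ satisfies $\sup_t\|z\|_1\le C(\|z(0)\|_1+\|\Sigma\|_*)$.*

*Proof.* Put $N(q)=\|q(0)\|_1+\|\phi_q\|_*$ and $N_0=N(v)+N(w)$. Lemma 4.2(a) gives $\sup_t\|q\|_1\le CN(q)$, and likewise for $v$ and $w$.

Apply Lemma 4.2(b) and (c) to $q_i\otimes v_j$ and $q_i\otimes w_j$ for $i\ne j$, and to $q_i\wedge v_i$ and $q_i\wedge w_i$. In each case $\Theta=0$ and $\mathcal N\le CN_0N(q)$. Also, $\|\omega\,b_i\otimes q_i\|_*\le C\delta_1N(q)$ by (4.6). Hence (4.7)–(4.9) give

$$N(q)\le C\big(\|z(0)\|_1+\|\Sigma\|_*\big)+C(N_0+\delta_1)N(q).\tag{4.11}$$

Taking $q=v$ and $q=w$ yields $N_0\le C\delta_1+C(N_0+\delta_1)N_0$. The quantity $N_0$ is continuous in $t_*$ and is at most $C\delta_1$ when $t_*=0$. For small $\delta_1$ it therefore remains at most $2C\delta_1$. This proves (4.10), and it lets us absorb the last term of (4.11). ∎

**Theorem 4.4 (Uniform stability).** *There is $\delta>0$ such that, under (2.3), the solution $U=U^{\nu,\kappa}$ of (3.3) has the following properties on $[0,T\ell]$.*

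*(a) $\|U_x\|_1+\|U_t\|_1+\nu\|U\|_1\le C\|U_0\|_{BV}$, and (4.1) holds.*

*(b) Each derivative of $U$ of positive order is bounded in $L^1\cap L^\infty$, uniformly in $\nu$, $\kappa$ and $t$.*

*(c) Every solution of*

$$Z_t+(F'(U)Z)_x=Z_{xx}+\nu\mathcal G'(U)Z+\Sigma\tag{4.12}$$

*satisfies $\|Z(t)\|_1\le C\big(\|Z(t_0)\|_1+\int_{t_0}^t\|\Sigma\|_1\big)$ for $0\le t_0\le t\le T\ell$.*

*Proof.* Suppose that (4.1) holds up to $t_*$. Apply Proposition 4.3, started at $t_0$, to the $u$-components of $Z$. The $p$-components solve a heat equation. We obtain

$$\|Z(t)\|_1\le C\Big(\|Z(t_0)\|_1+\int_{t_0}^t\|\Sigma\|_1\Big)+C\nu\int_{t_0}^t\|Z\|_1 .$$

Since $\nu t\le T$, Gronwall's inequality gives (c) up to $t_*$.

Both $U_x$ and $U_t$ solve (4.12) with $\Sigma=0$. Their initial norms are at most $C\|U_0\|_{BV}$, because the data are mollified at unit scale. Also $\nu\|U(t)\|_1\le\nu\|U(0)\|_1+T\sup\|U_t\|_1$. This proves the bound in (a) up to $t_*$.

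Choose $\delta$ so that this bound is at most $\delta_1/2$. By continuity, (4.1) then holds up to $T\ell$. Finally, (b) follows from (a) and the smoothness of the data, by heat kernel estimates on time intervals of unit length. ∎

## 5. Viscous Problem: Convergence

We prove that $U^{\nu,0}$ converges by estimating its derivative with respect to $\nu$. This leads to (4.5) with $\gamma\ne0$. Assume (2.3), and set

$$\gamma=\nu^{1/4},\qquad L=\nu^{-1/2},\qquad\text{so that}\qquad \gamma^2\ell=\ell/L=L.$$

By Theorem 4.4(b), $\|v_x\|_1+\|w_x\|_1\le C$.

When only one family is involved, we drop its index and write

$$\mathcal L=\mathcal L_{ii},\qquad\mathcal T=\mathcal D_y-\mathcal D_x,\qquad\partial^\pm=\partial_y\pm\partial_x .$$

**Lemma 5.1.** *For each family, $\|\mathbf 1_{d\le2L}\,v\wedge w\|_*\le C\nu^{-3/4}$.*

*Proof.* Let $X=(v\otimes v,\;v\wedge w,\;\epsilon\varpi)$, with $\varpi$ as in the proof of Lemma 4.2 and $\epsilon\|\varpi\|_1=1$. By (4.10) and Lemma 4.2(a),

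$$\sup_t\|X\|_1+\|\mathcal LX\|_*+\big\||X||\nabla\hat X|^2\big\|_*\le C .$$

The function $\Phi=X_1X_2/|X|$ is homogeneous of degree one in $X$. The chain rule thus gives $|\mathcal L\Phi|\le C|\mathcal LX|+C|X||\nabla\hat X|^2$, and so $\|\mathcal L\Phi\|_*\le C$. By (4.6), $\mathcal TX_1=X_2+v\wedge b$. Hence

$$\mathcal T\Phi=\frac{X_2^2}{|X|}+\hat X_2\,(v\wedge b)-X_1\,\partial^-\hat X_2 .$$

Choose a periodic $\psi(y-x)$ with $\psi'=\mathbf 1_{d\le2L}-4L\nu$ and $|\psi|\le CL$. Integrate the identity

$$\frac d{dt}\iint\psi\Phi=\iint\psi\,\mathcal L\Phi+\iint\psi'\,\mathcal T\Phi$$

in time. The two terms containing $\psi$ are $O(L)$. In the term containing $\psi'$:

- The part with $v\wedge b$ is $O(L)$, because $\int|\psi'|\le CL$ and $\|b\|_\infty\le C\nu$.
- The part with $X_1\partial^-\hat X_2$ is $O(\ell^{1/2})=O(L)$, by the Cauchy–Schwarz inequality.
- The part $4L\nu X_2^2/|X|$ is $O(L\nu\ell)=O(L)$.

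It follows that $\|\mathbf 1_{d\le2L}X_2^2/|X|\|_*\le CL$. The Cauchy–Schwarz inequality now gives $\|\mathbf 1_{d\le2L}X_2\|_*\le C(L\ell)^{1/2}=C\nu^{-3/4}$. ∎

**Proposition 5.2.** *After decreasing $\delta_1$ and $\delta$ if necessary, every solution of (4.5) with $\gamma=\nu^{1/4}$ satisfies*

$$\sup_t\|z\|_1\le C\big(\|z(0)\|_1+\|\Sigma\|_*+L\big).$$

*Proof.* Now put $N(q)=\|q(0)\|_1+\|\phi_q\|_*+L$. Lemma 4.2(a), applied to $X=(q_i,v_i)$ with $\Theta=(\gamma v_i,0)$, gives $\sup_t\|q\|_1\le CN(q)$. By (4.7), it suffices to show that

$$\|\omega W_{ij}\|_*\le CM,\qquad M:=\delta_1N(q)+L.\tag{5.1}$$

**Step 1: different families.** Let $i\ne j$ and $\alpha\in\{v_j,w_j\}$. Take $X=(q_i\otimes\alpha,\;v_i\otimes\alpha)$. The only nonzero entry of $\Theta$ is $\gamma v_i\otimes\alpha$, so $\mathcal N\le CM$ by (4.10). Lemma 4.2(b) bounds $\omega X$. Part (c) bounds $\omega\nabla(v_i\otimes\alpha)$, and then $\omega\nabla(q_i\otimes\alpha)$. With (4.8), this proves (5.1).

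**Step 2: corrected Wronskians.** Let $i=j$. Choose a smooth, odd, periodic function $\vartheta$ of $s=y-x$ such that $\vartheta=s$ for $|s|\le L$ and $\vartheta=0$ for $2L\le|s|\le\ell/2$. We may require $|\vartheta^{(r)}|\le CL^{1-r}$ for $0\le r\le3$. For $\alpha\in\{v,w\}$, define

$$S_\alpha=\tfrac12(v\otimes\alpha+\alpha\otimes v),\qquad A_\alpha=\tfrac12\,v\wedge\alpha,$$

$$Y_\alpha=q\wedge\alpha-\gamma\vartheta S_\alpha,\qquad Z_\alpha=(1-\vartheta')S_\alpha .$$

Direct computation, with (4.6) in the last line, gives

$$\begin{aligned}
\mathcal L(q\wedge\alpha)&=\gamma\big(\partial^+A_\alpha-\partial^-S_\alpha\big)+\phi_q\wedge\alpha+q\wedge\phi_\alpha,\\
\mathcal L(\vartheta S_\alpha)&=\vartheta\,\mathcal LS_\alpha+\vartheta'\,\mathcal TS_\alpha-\partial^-(\vartheta'S_\alpha),\\
\mathcal TS_\alpha&=\big(\lambda(x)+\lambda(y)-\partial^+\big)A_\alpha+\alpha\wedge(w+b).
\end{aligned}$$

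Since $\partial^+\vartheta'=0$, these combine to

$$\mathcal LY_\alpha=-\gamma\,\partial^-Z_\alpha+\gamma\,\partial^+\big((1+\vartheta')A_\alpha\big)+\Xi_\alpha,\tag{5.2}$$

where

$$\Xi_\alpha=\phi_q\wedge\alpha+q\wedge\phi_\alpha-\gamma\vartheta\,\mathcal LS_\alpha-\gamma\vartheta'\big[(\lambda(x)+\lambda(y))A_\alpha+\alpha\wedge w+\alpha\wedge b\big].$$

We estimate the terms of $\Xi_\alpha$ in $\|\cdot\|_*$. By (4.10), the first two are $O(\delta_1N(q))$ and the third is $O(\gamma L)$. Both $A_\alpha$ and $\alpha\wedge w$ are multiples of $v\wedge w$, so by Lemma 5.1 they contribute $O(\gamma\nu^{-3/4})=O(L)$. The term with $b$ is $O(\gamma L)$. Hence $\|\Xi_\alpha\|_*\le CM$.

We also have $\|\mathcal LA_\alpha\|_*\le C$, and

$$\|\mathcal LZ_\alpha\|_*\le C\|\mathcal LS_\alpha\|_*+CL^{-1}\big(\|S_\alpha\|_*+\|\nabla S_\alpha\|_*\big)\le CL .$$

The vector $X=(Y_\alpha,Z_\alpha,A_\alpha)$ vanishes on $x=y$. By (5.2), it satisfies the hypothesis of Lemma 4.2 with $|\Theta|\le C\gamma(|Z_\alpha|+|A_\alpha|)$, and with $C\gamma$ in place of $\gamma$. Thus $\mathcal N\le CM+C\gamma^2\ell\le CM$, and

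$$\|\omega Y_\alpha\|_*\le CM .$$

For $\alpha=v$ we have $A_v=0$. Moreover, $Z_v$ is supported in $d\ge L$, so

$$\|\omega Z_v\|_*+\|\omega\nabla Z_v\|_*\le C\ell e^{-c_0L}\le C.$$

Lemma 4.2(c) and (5.2) then give $\|\omega\nabla Y_v\|_*\le CM$.

**Step 3: conclusion.** Substitute the definition of $Y_\alpha$ into (4.9), and use

$$\mathcal D_x(\vartheta\,v\otimes v)=\vartheta\,(w+b)\otimes v+\vartheta'\,v\otimes v .$$

The result is

$$W_{ii}=\mathcal D_xY_v-Y_w-\gamma Z_v-\gamma\vartheta A_w+b\otimes q+\gamma\vartheta\,b\otimes v .$$

Step 2 controls the first three terms. The fourth is $O(\gamma L)$, since $\|\omega A_w\|_*\le C$ by Lemma 4.2(b). The last two are $O(M)$ by (4.6). This proves (5.1). ∎

**Theorem 5.3 (Vanishing viscosity solution).** *Assume (2.3). In the original variables, there is a weak solution $U\in C([0,T];L^1(\Omega))$ of (2.2), with $U(0)=U_0$, such that*

$$\sup_{t\le T}\|U^{\nu,\kappa}-U\|_{L^1}\le C\nu^{1/4}\qquad\text{for all small }\nu\text{ and all }\kappa\in[0,1].\tag{5.3}$$

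*It satisfies $\|U(t)\|_{BV}\le C\|U_0\|_{BV}$ and depends Lipschitz continuously on $U_0$ in $L^1$. It obeys the entropy inequality for every entropy that is smooth and convex on the range of the solutions $U^{\nu,0}$.*

*Proof.* The derivative $\partial_\kappa U^{\nu,\kappa}$ solves (4.12) with zero data and source $\nu\mathcal KU^{\nu,\kappa}$. By Theorem 4.4 and (2.5), its $L^1$ norm in the original variables is at most $C\sqrt\nu$. It remains to treat $\kappa=0$.

Let $Z=\gamma\nu\,\partial_\nu U^{\nu,0}$, where the derivative is taken at fixed original variables. In stretched variables, $Z$ solves (4.12) with $\Sigma=\gamma U^{\nu,0}_{xx}$, and $\|Z(0)\|_1\le C$.

Proposition 5.2 applies to the $u$-components of $Z$. For the $p$-components, the source $\gamma\partial_x(p_x)$ contributes at most $C\gamma\ell^{1/2}\le CL$, by the heat kernel estimate. Therefore

$$\|Z(t)\|_1\le CL+C\nu\int_0^t\|Z\|_1 ,$$

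and Gronwall's inequality gives $\|Z\|_1\le CL$.

Returning to the original variables multiplies $L^1$ norms by $\nu$. Hence $\|\partial_\nu U^{\nu,0}\|_{L^1}\le CL/\gamma=C\nu^{-3/4}$. This is integrable at $\nu=0$, which proves the existence of the limit and (5.3).

The equation and the entropy inequalities pass to the limit, since the convergence is strong and the solutions are uniformly bounded. The bound on the variation follows from Theorem 4.4(a). Lipschitz dependence follows from Theorem 4.4(c), by differentiating along a segment of initial data. ∎

For (2.1), the energy density of [5] is a convex function of $U$ near the origin, with flux $-EH$. So $U$ satisfies the energy law of [5] as an inequality, which allows for losses at shocks.

## 6. Fully Discrete Scheme: Error Estimates

We now prove the two main results. Both are stated in the original variables. On each slab, $\pi_t^-$ and $\pi_t^+$ denote the Gauss–Radau projections in time onto polynomials of degree $k$. They preserve moments up to degree $k-1$, and they interpolate at the right and left endpoint respectively.

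**Theorem 6.1 (Error estimate past shocks).** *Let $k\ge1$ and $\nu=h^\beta$, with*

$$0<\beta<\frac{2k}{2k+3}.$$

*Let $U_0$ satisfy (2.3), and let $U$ be the solution given by Theorem 5.3. For small $h$, the scheme (3.1) has a unique solution, and*

$$\sup_{0\le t\le T}\|U_h(t)-U(t)\|_{L^1(\Omega)}\le Ch^{\beta/4}.\tag{6.1}$$

*Moreover, $\|U_h\|_{L^\infty}\le C\|U_0\|_{BV}+o(1)$ as $h\to0$. If $k\ge2$, the same bound holds for $\sup_t\operatorname{TV}(U_h(t))$.*

*Proof.* We use stretched variables and compare $U_h$ with $V=U^{\nu,1}$. The condition on $\beta$ says precisely that

$$\varepsilon^k\ell^{3/2}\to0.\tag{6.2}$$

Write $e=U_h-V=\zeta-\eta$, where $\eta=V-\pi_h\pi_t^-V$ and $\zeta^0=0$. By Theorem 4.4(b), $\langle\eta\rangle+|\eta|_h\le C\varepsilon^k$.

Let $\|\cdot\|_-$ be the norm of $H^{-s}(\Omega_\ell)$, with $s=2k+4$, and define

$$m_n=\varepsilon^k+\max_{i\le n}\|\zeta^i\|_- .$$

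A direct energy estimate would produce a factor $e^{C\ell}$. To avoid it, we control the $L^2$ error by $m_n$ and estimate $m_n$ by duality.

**Step 1: energy estimate.** By the choice of projections, the time derivative and jump terms of $\eta$ vanish against $W_h$. By (3.2), $\zeta$ therefore satisfies (3.4) with $\varrho=C\varepsilon^k$.

Every $\varphi\in V_h$ satisfies $\|\varphi(\cdot+r)-\varphi\|_2^2\le C|r|(|r|+\varepsilon)|\varphi|_h^2$. Mollifying at a fixed scale $\mu\ge\varepsilon$, we obtain

$$\|\varphi\|_2\le C\mu|\varphi|_h+C_\mu\|\varphi\|_- .$$

Apply this to $\zeta(t)$ for $t\in T_n$, and bound $\|\zeta(t)-\zeta^{n+1}\|_-$ by (3.6). This gives

$$\int_{T_n}\|\zeta\|_2^2\,dt\le(C\mu^2+C_\mu\varepsilon)\int_{T_n}\|\zeta\|_h^2\,dt+C_\mu\varepsilon\,m_{n+1}^2 .$$

By (3.6) we also have $\varepsilon\|\zeta^{n+1}\|_2^2\le C\int_{T_n}\|\zeta\|_h^2\,dt+C\varepsilon^{2k+1}$. Choose first $\mu$ and then $\varepsilon$ small. Then (3.5) becomes

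$$(1+c\varepsilon)\|\zeta^{n+1}\|_2^2+c\int_{T_n}\|\zeta\|_h^2\,dt\le\|\zeta^n\|_2^2+C\varepsilon\,m_{n+1}^2 .$$

Iterating and summing this inequality, and using (3.7), we obtain

$$\sup_{t\le t^n}\|\zeta\|_2\le Cm_n,\qquad\int_0^{t^n}\|\zeta\|_h^2\,dt\le C\ell m_n^2,\qquad m_{n+1}\le Cm_n .\tag{6.3}$$

**Step 2: duality.** Take $\varphi^n$ smooth with $\|\varphi^n\|_{H^s}\le1$. Let $\varphi$ solve the adjoint problem

$$\varphi_t+\varphi_{xx}+F'(V)^T\varphi_x+\nu\mathcal G'(V)^*\varphi=0,\qquad\varphi(t^n)=\varphi^n .$$

By duality, Theorem 4.4(c) gives $\|\varphi\|_\infty\le C$ on $[0,t^n]$, and hence $\|\varphi\|_2\le C\ell^{1/2}$. Parabolic estimates on unit time intervals then yield

$$\|\varphi\|_{W^{1,\infty}}\le C,\qquad\|\varphi\|_{H^s}\le C\ell^{1/2}.$$

The equation converts spatial regularity into temporal regularity. So $\psi=\varphi-\pi_h\pi_t^+\varphi$ satisfies $\|\psi\|_h\le C\varepsilon^k\ell^{1/2}$.

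Let $\mathcal R(U_h,\varphi)$ be the left side of (3.1), in stretched variables, summed over the slabs up to $t^n$. Then $\mathcal R(U_h,\cdot)$ vanishes on $W_h$, and $\mathcal R(V,\cdot)$ vanishes on all piecewise smooth functions. Thus

$$\mathcal R(U_h,\varphi)-\mathcal R(V,\varphi)=\mathcal R(U_h,\psi)-\mathcal R(V,\psi).\tag{6.4}$$

Consider the right side. The function $\psi$ is orthogonal to the $V_h$-valued polynomials of degree $k-1$ in time, and its value at the start of each slab is orthogonal to $V_h$. The time derivative and jump terms of $U_h$ therefore vanish. In $\int(V_t,\psi)$ we may replace $V_t$ by its projection error, which is $O(\varepsilon^k)$ in $L^2$. By (3.2) and (6.3), the right side of (6.4) is bounded by

$$C\varepsilon^k\ell^{1/2}\int_0^{t^n}\big(\|\zeta\|_h+\varepsilon^k\big)\,dt\le C\varepsilon^k\ell^{3/2}m_n .$$

On the left side $\varphi$ is smooth, so the numerical fluxes drop out. After integration by parts it equals

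$$(e^n,\varphi^n)-(e^0,\varphi^0)-\int_0^{t^n}\Big[(e,\varphi_t+\varphi_{xx})+\big(F(U_h)-F(V),\varphi_x\big)+\nu\big(\mathcal G(U_h)-\mathcal G(V),\varphi\big)\Big]dt .$$

The terms of the integrand that are linear in $e$ cancel, by the adjoint equation. What remains is at most $C\int\|e\|_2^2\,dt\le C\ell m_n^2$. Also,

$$|(e^0,\varphi^0)|=|(\eta^0,\varphi^0-\pi_h\varphi^0)|\le C\varepsilon^{2k}\ell^{1/2}\le C\varepsilon^k.$$

Taking the supremum over $\varphi^n$, and then the maximum over time levels, we obtain

$$m_n\le C_1\varepsilon^k+C\big(\varepsilon^k\ell^{3/2}+\ell m_n\big)m_n,\qquad C_1\ge1.\tag{6.5}$$

**Step 3: induction.** We have $m_0=\varepsilon^k$. Suppose that $m_{n-1}\le2C_1\varepsilon^k$. By (6.3), $m_n\le C\varepsilon^k$. By (6.2), the factor multiplying $m_n$ in (6.5) is then less than $\frac12$ for small $h$, uniformly in $n$. Hence $m_n\le2C_1\varepsilon^k$. We conclude that

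$$\sup_t\big(\|\zeta\|_2+\|e\|_2\big)\le C\varepsilon^k .$$

In the original variables, this gives $\|U_h-V\|_{L^1}\le C\nu\ell^{1/2}\varepsilon^k\le C\nu^2$. Together with (5.3), it proves (6.1).

Finally, inverse inequalities give $\|\zeta\|_\infty\le C\varepsilon^{k-1/2}$ and $\operatorname{TV}(\zeta)\le C\ell^{1/2}\varepsilon^{k-1}$. The first tends to zero, and by (6.2) so does the second when $k\ge2$. The projection $\pi_h\pi_t^-$ is bounded in $L^\infty$ and in $L^\infty_t(BV)$. The remaining claims therefore follow from Theorem 4.4(a). ∎

In particular, for small $\delta$ and $h$, the numerical solution stays in the region where $f$ and $G$ were not modified.

The proof of (6.1) is unchanged if $V_h$ is replaced by the trigonometric polynomials of degree at most $1/h$. It therefore also gives convergence of a fully discrete Fourier spectral viscosity method for systems. There $k$ is only the degree in time, and any $\beta<1$ is allowed once $k$ is large.

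We next show that the viscosity does not destroy high order accuracy.

**Theorem 6.2 (Error estimate for smooth solutions).** *Let $k\ge1$ and $\nu=h^\beta$, with $0<\beta<1$. There is $\delta_2>0$ such that, if $U$ is a $C^\infty$ solution of (2.2) on $\Omega\times[0,T]$ with $|U|\le\delta_2$, then for small $h$*

$$\sup_{0\le t\le T}\|U_h(t)-U(t)\|_{L^2(\Omega)}\le Ch^{k+1-\beta/2}.$$

*The constant $C$ depends on $U$.*

*Proof.* We work in the original variables. Let $\rho_h$ be the mean preserving elliptic projection for $a_h$, whose error is $O(h^{k+1})$ in the norm $\langle\cdot\rangle$; see [1]. Write $e=U_h-U=\zeta-\eta$, with $\eta=U-\rho_h\pi_t^-U$.

Since $U$ is smooth, $\nu U_{xx}+\mathcal KU$ and $\chi_\nu U_0-U_0$ are smaller than any power of $\nu$. In particular, $\|\zeta^0\|_2\le Ch^{k+1}$.

**Step 1: error equation.** The time derivative and jump terms of $\eta$ equal $\int_{T_n}(U_t-\rho_hU_t,\varphi)\,dt$. Its viscous term is $\nu a_h(\eta,\varphi)=-\nu\big((U-\pi_t^-U)_{xx},\varphi\big)$. Both involve functions that are $O(h^{k+1})$ in $L^2$. Using (3.2), we may apply (3.7) in stretched variables and scale back to get

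$$\sup_{T_n}\|\zeta\|_2\le C\big(\|\zeta^n\|_2+h^{k+1}\big).\tag{6.6}$$

Assume inductively that $\|\zeta^n\|_2\le(h\nu)^{1/2}$. Then (6.6) and an inverse inequality give $\|e\|_\infty\le C\nu^{1/2}$ on $T_n$.

Expand $F$ about $U$, and use $\widehat F(U_h^-,U_h^+)=F(\{U_h\})+O(|[U_h]|)$. We find

$$\int_{T_n}\big[(\zeta_t,\varphi)+\nu a_h(\zeta,\varphi)\big]dt+(\zeta^{n,+}-\zeta^n,\varphi^{n,+})=\int_{T_n}\big[c^0(\zeta,\varphi)+r(\varphi)\big]dt,$$

where

$$c^0(\zeta,\varphi)=\sum_j\int_{I_j}F'(U)\zeta\cdot\varphi_x\,dx+\sum_j\big(F'(U)\{\zeta\}\cdot[\varphi]\big)_{j+1/2},$$

$$|r(\varphi)|\le C\big(h^{k+1}+\|\zeta\|_2\big)\|\varphi\|_2+C\big(h^{k+1}+h|\zeta|_h+\nu^{1/2}\|\zeta\|_2\big)|\varphi|_h .$$

**Step 2: symmetrization.** Strict hyperbolicity of $f'$ provides a smooth symmetric matrix $S(U)=I+O(\delta_2)$ such that $SF'$ is symmetric. Put $S^n=S(U(\cdot,t^n))$ and $\mathcal E^n=(S^n\zeta^n,\zeta^n)$. We test with $\varphi=\pi_h(S^n\zeta)$.

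Freezing $S^n$ on each element shows that $|S^n\zeta-\varphi|_h\le C\|\zeta\|_2$. For small $\delta_2$, it follows that

$$a_h(\zeta,\varphi)\ge c|\zeta|_h^2-C\|\zeta\|_2^2,\qquad|\varphi|_h\le C\|\zeta\|_h.$$

Since $SF'$ is symmetric, integration by parts gives $|c^0(\zeta,S(U)\zeta)|\le C\|\zeta\|_2^2$. As $S^n-S(U)=O(h)$ on $T_n$, we obtain

$$|c^0(\zeta,\varphi)|\le C\|\zeta\|_2^2+Ch\|\zeta\|_2|\zeta|_h .$$

The time derivative and jump terms are at least $\frac12(S^n\zeta^{n+1},\zeta^{n+1})-\frac12\mathcal E^n$.

Because $h/\nu\to0$, Young's inequality lets us absorb every term containing $|\zeta|_h$ into the viscous term. With (6.6), this leaves

$$\mathcal E^{n+1}\le(1+C\Delta t)\,\mathcal E^n+C\Delta t\,h^{2k+2}/\nu .$$

Hence $\|\zeta^{n+1}\|_2\le Ch^{k+1}\nu^{-1/2}$. This is $o((h\nu)^{1/2})$, so the induction closes. The estimate between time levels follows from (6.6). ∎

## 7. Conclusions

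We have shown that a fully discrete DG method of arbitrary order converges past shock formation for the one-dimensional Maxwell system with Lorentz, Kerr and Raman responses. The whole sequence converges to the vanishing viscosity solution, with an a priori error bound. With the same parameters, the method has order greater than $k+\frac12$ for smooth solutions. The results apply to all strictly hyperbolic systems coupled to ODEs.

The analysis has limits. The data must be small in $BV$, with a threshold that depends on $T$. The viscous length $\nu=h^\beta$ is larger than the mesh size, although $\beta$ can approach one as $k$ grows. We do not treat viscosities of size $h$ or the unmodified schemes of [5], and we claim no discrete energy identity for (3.1). The exponents are not claimed to be sharp, and no numerical experiments are reported. Large data and higher dimensions remain open for the full model.
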